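\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\mres}{\mathbin{\llcorner}}
\newcommand{\wto}{\overset{*}{\rightharpoonup}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\smallskip\textsc{Step #1:}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
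\DeclareMathOperator{\Lip}{Lip}

\title{The logarithmic scale in De Giorgi's phase-field approximation of the Willmore functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E_\eps$ be the Allen-Cahn energy, and let $G_\eps$ be the square of its first variation integrated against its density. De Giorgi conjectured that $G_\eps$ approximates a multiple of the Willmore functional, and Bellettini, Freguglia and Picenni proved that the multiple is zero. We find the scale at which the curvature reappears. In every dimension the functionals $\lambda E_\eps+|\log\eps|\,G_\eps$, defined on $W^{2,2}_{\rm loc}$, $\Gamma$-converge at bounded $C^2$ sets to a multiple of the perimeter plus $k$ times the Willmore functional. The constant $k$ is positive and explicit, and equals $128\sqrt2$ for De Giorgi's potential. The same method proves in every dimension the modified conjecture, which R\"oger and Sch\"atzle settled in dimensions $2$ and $3$. We also show that the limit measures are integral varifolds, and that a bound on $E_\eps+G_\eps$ already forces equipartition of energy.

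\medskip
\noindent{\bf Mathematics Subject Classification 2020:} 49J45, 49Q20.
\end{abstract}

\section{Introduction}

Given a potential $W\ge0$ with consecutive zeros $a<b$ and an open set $\Omega\subset\R^n$, $n\ge2$, consider
\begin{gather*}
E_\eps(u,\Omega):=\int_\Omega\Big[\eps|\nabla u|^2+\frac{W(u)}\eps\Big]dx,\\
G_\eps(u,\Omega):=\int_\Omega\Big[2\eps\Delta u-\frac{W'(u)}\eps\Big]^2\Big[\eps|\nabla u|^2+\frac{W(u)}\eps\Big]dx .
\end{gather*}
Let $\chi_E^{a,b}$ be the function equal to $b$ on $E$ and to $a$ elsewhere. By the theorem of Modica and Mortola \cite{MM}, the $\Gamma$-limit of $E_\eps$ at $\chi^{a,b}_E$ is $\sigma\Per(E,\Omega)$, where $\sigma:=2\int_a^b\sqrt W$. In \cite[Conjecture 4]{DG} De Giorgi proposed a second order counterpart, involving the Willmore functional
\[
\mathcal W(\Sigma,\Omega):=\int_{\Sigma\cap\Omega}H^2\,d\Hn ,
\]
where $H$ is the sum of the principal curvatures. With the normalization of \cite{BFP} it reads as follows.

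\begin{conjecture}
Let $W(u)=1-\cos u$, $a=0$, $b=2\pi$ and $\lambda>0$. There is a constant $k$ such that, whenever $\Sigma=\partial E$ is of class $C^2$,
\[
\Gamma(L^1(\Omega))\text{-}\lim_{\eps\to0^+}(\lambda E_\eps+G_\eps)(\chi_E^{a,b},\Omega)=\lambda\sigma\Hn(\Sigma\cap\Omega)+k\,\mathcal W(\Sigma,\Omega).
\]
\end{conjecture}

Most of the later work concerns the variant introduced by Bellettini and Paolini \cite{BP}, in which $G_\eps$ is replaced by
\[
\widehat G_\eps(u,\Omega):=\int_\Omega\frac1\eps\Big[2\eps\Delta u-\frac{W'(u)}\eps\Big]^2dx .
\]
They proved the upper bound with a positive $k$. The lower bound, known as the modified conjecture, was obtained in special cases in \cite{BM05,Mos}, and for $n\in\{2,3\}$ and the quartic potential by R\"oger and Sch\"atzle \cite{RS}; see \cite{NT} for another proof when $n=2$. The proof in \cite{RS} goes through the energy and discrepancy measures
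\[
\mu_\eps:=\frac1\sigma\Big[\eps|\nabla u_\eps|^2+\frac{W(u_\eps)}\eps\Big]\Leb^n,\qquad
\xi_\eps:=\Big[\eps|\nabla u_\eps|^2-\frac{W(u_\eps)}\eps\Big]\Leb^n .
\]
It shows that $\xi_\eps\to0$ and that the limits of $\mu_\eps$ are integral varifolds, as Hutchinson and Tonegawa \cite{HT} had done for critical points. In higher dimensions Nguyen and Wang \cite{NW} reach these conclusions for uniformly bounded functions whose diffuse mean curvature is bounded in $L^q$, with $q>n-1$. To our knowledge the modified conjecture has remained open for $n\ge4$.

The original conjecture was settled by Bellettini, Freguglia and Picenni \cite{BFP}: it is true, but with $k=0$. For radial functions with $E_\eps+G_\eps$ bounded they also proved integrality and $\xi_\eps\wto0$ away from the origin, and they asked whether $\xi_\eps\wto0$ in general.

\paragraph{}
Our main result is that $G_\eps$ does approximate the Willmore functional, once it is multiplied by $|\log\eps|$. In every dimension, with the functionals defined on $W^{2,2}_{\rm loc}$,
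\[
\Gamma(L^1(\Omega))\text{-}\lim_{\eps\to0^+}\big(\lambda E_\eps+|\log\eps|\,G_\eps\big)(\chi_E^{a,b},\Omega)=\lambda\sigma\Hn(\Sigma\cap\Omega)+k_W\,\mathcal W(\Sigma,\Omega),
\]
where
\begin{equation}\label{eq:k}
k_W:=\frac{4\sigma^2}{\kappa_a^{-1}+\kappa_b^{-1}},\qquad \kappa_c:=\sqrt{W''(c)/2}.
\end{equation}
Thus $k_W=128\sqrt2$ for $W(u)=1-\cos u$, and $k_W=256/9$ for $W(u)=(1-u^2)^2$. It follows that the conclusion of \cite{BFP} holds for $\lambda E_\eps+\Lambda_\eps G_\eps$ exactly when $\Lambda_\eps=o(|\log\eps|)$. The same proof gives the modified conjecture for every $n$, and a positive answer in $W^{2,2}_{\rm loc}$ to the question on $\xi_\eps$.

The upper bound develops the idea of \cite{BFP}, which is to prescribe the discrepancy of the one-dimensional profile. This spreads the force exerted by the curvature over a layer of thickness $\eps L$, at a cost of order $1/L$. In \cite{BFP} the length $L$ is fixed as $\eps\to0$. We let the layer extend until $W(u)$ is almost of order $\eps$, which happens at distance about $\eps|\log\eps|/(2\kappa_c)$ on the side of the well $c$.

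The lower bound rests on two estimates. The first (Lemma~\ref{lem:key}) is an integral substitute for Modica's pointwise inequality \cite{Mod}. It controls the gradient of the positive part of the discrepancy through one integration by parts. No pointwise elliptic estimate is used, and this is why the dimension plays no role. The second (Lemma~\ref{lem:volume}) bounds, with the sharp constant, the volume over which an arbitrary function can spread the force. After these, we follow the general plan of \cite{Ilm,HT,RS}: monotonicity, equipartition, rectifiability, integrality, and locality of the mean curvature.

\paragraph{}
Section~\ref{sec:stat} contains the statements and some preliminary facts. In Section~\ref{sec:gamma} we build the recovery sequences and reduce the lower bounds to a theorem on the limit measures. The two estimates are proved in Section~\ref{sec:est}, and that theorem in Section~\ref{sec:int}.

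\section{Statements and preliminary lemmas}\label{sec:stat}

\subsection{Assumptions on $W$ and main results}

We consider potentials $W\colon\R\to[0,+\infty)$ such that
\begin{description}
\item[(W1)] $W$ is of class $C^2$,
\item[(W2)] $W(a)=W(b)=0$ and $W>0$ in $(a,b)$,
\item[(W3)] $W''(a)$ and $W''(b)$ are positive.
\end{description}
These suffice for the upper bounds. For the lower bounds we also assume
\begin{description}
\item[(W4)] either $\inf_{\R\setminus(a,b)}W''>0$ (double-well case), or $W$ has period $b-a$ (periodic case).
\end{description}
Both $(1-u^2)^2$ and $1-\cos u$ are admissible. The functionals $G_\eps$ and $\widehat G_\eps$ are set equal to $+\infty$ outside $W^{2,2}_{\rm loc}(\Omega)$.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $\lambda>0$, and let $W$ satisfy (W1)--(W4). Let $E\subset\R^n$ be a bounded open set of class $C^2$ with boundary $\Sigma$, and let $\Omega\subset\R^n$ be open with $\Hn(\Sigma\cap\partial\Omega)=0$. If $\Lambda_\eps>0$ and $\Lambda_\eps/|\log\eps|\to\ell\in[0,+\infty)$, then
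\[
\Gamma(L^1(\Omega))\text{-}\lim_{\eps\to0^+}(\lambda E_\eps+\Lambda_\eps G_\eps)(\chi_E^{a,b},\Omega)=\lambda\sigma\Hn(\Sigma\cap\Omega)+\ell\,k_W\,\mathcal W(\Sigma,\Omega),
\]
with $k_W$ as in \eqref{eq:k}. If $\ell=+\infty$ and $\mathcal W(\Sigma,\Omega)>0$, the $\Gamma$-limit is $+\infty$.
\end{theorem}

\begin{theorem}\label{thm:mod}
For $n,\lambda,W,E,\Omega$ as in Theorem~\ref{thm:main},
\[
\Gamma(L^1(\Omega))\text{-}\lim_{\eps\to0^+}(\lambda E_\eps+\widehat G_\eps)(\chi_E^{a,b},\Omega)=\lambda\sigma\Hn(\Sigma\cap\Omega)+2\sigma\,\mathcal W(\Sigma,\Omega).
\]
\end{theorem}

In both theorems the lower bound holds for every open set $\Omega$ and every $E$ that is of class $C^2$ in $\Omega$. It is a consequence of the next result.

\begin{theorem}\label{thm:int}
Let $n\ge2$, let $\Omega\subset\R^n$ be open and let $W$ satisfy (W1)--(W4). Let $\eps\to0^+$ along a sequence and let $u_\eps\in W^{2,2}_{\rm loc}(\Omega)$. Assume that $E_\eps(u_\eps,\Omega)$ is bounded, together with one of
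\[
\text{\rm(a) } G_\eps(u_\eps,\Omega),\qquad \text{\rm(b) } |\log\eps|\,G_\eps(u_\eps,\Omega),\qquad \text{\rm(c) } \widehat G_\eps(u_\eps,\Omega).
\]
Then $|\xi_\eps|(K)\to0$ for every compact $K\subset\Omega$.

Assume moreover that $\mu_\eps\wto\mu$ in $\Omega$. In cases {\rm(b)} and {\rm(c)}, $\mu$ is the weight of an integral $(n-1)$-varifold with generalized mean curvature $\mathbf H\in L^2(\mu)$, and respectively
\begin{equation}\label{eq:lsc}
k_W\int|\mathbf H|^2d\mu\le\liminf_{\eps\to0^+}|\log\eps|\,G_\eps(u_\eps,\Omega),\qquad
2\sigma\int|\mathbf H|^2d\mu\le\liminf_{\eps\to0^+}\widehat G_\eps(u_\eps,\Omega).
\end{equation}
\end{theorem}

Below the logarithmic scale there is no restriction at all on the limit measure. The following corollary extends the main theorem of \cite{BFP}, and the example given there of concentration to a Dirac mass.

\begin{corollary}\label{cor:below}
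Let $W$ satisfy (W1)--(W3) and let $0<\Lambda_\eps=o(|\log\eps|)$. Each of the following is achieved by some family $\{u_\eps\}\subset C^2(\R^n)$ with $\Lambda_\eps G_\eps(u_\eps,\R^n)\to0$.
\begin{itemize}
\item[(i)] $\|u_\eps-\chi^{a,b}_E\|_{L^1}\to0$ and $E_\eps(u_\eps,\R^n)\to\sigma\Per(E)$, for any given set $E$ of finite perimeter.
\item[(ii)] $\mu_\eps\wto\mu$ and $E_\eps(u_\eps,\R^n)\to\sigma\mu(\R^n)$, for any given finite positive measure $\mu$.
\end{itemize}
\end{corollary}

\begin{remark}
We work with square integrable second derivatives, as in \cite{RS}, whereas the conjecture is stated in \cite{BFP} on the larger space $W^{2,1}$. Our recovery sequences are of class $C^2$, so the upper bounds and the case $\ell=0$ hold for either choice. The proof of Theorem~\ref{thm:int} uses $\nabla^2u_\eps\in L^2_{\rm loc}$, with no bound on the norm, to integrate by parts. We do not know whether cases (a) and (b), and with them the lower bound for $\ell>0$, extend to $W^{2,1}$.
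\end{remark}

\subsection{Rescaled quantities and the energy near the wells}\label{sub:not}

We write $u$ for $u_\eps$ and set
\begin{gather*}
L:=|\log\eps|,\qquad D:=\eps\nabla,\qquad m:=\eps^{-1}\Leb^n,\qquad p:=|Du|,\\
e:=p^2+W(u),\qquad \xi:=p^2-W(u),\qquad f:=2\,D\cdot Du-W'(u).
\end{gather*}
Then $\sigma\mu_\eps=e\,m$, $\xi_\eps=\xi\,m$, and
\[
G_\eps=\eps^{-2}\int f^2e\,dm,\qquad \widehat G_\eps=\eps^{-2}\int f^2\,dm .
\]
The norm of $L^2(A,m)$ is denoted by $\|\cdot\|_A$.

In the rest of this subsection, and in Sections~\ref{sec:est} and~\ref{sec:int}, the hypotheses of Theorem~\ref{thm:int} are in force and $\eps$ is small. The letter $K$ denotes a compact subset of $\Omega$. Constants $C$ may depend on $n$, $W$, the assumed bounds, and $K$ or the test function at hand, but not on $\eps$. Setting $\gamma:=1/L$ in case (b) and $\gamma:=1$ in cases (a) and (c), we have
\begin{equation}\label{eq:hyp}
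\int_\Omega e\,dm\le C,\qquad \int_\Omega f^2\min\{e,1\}\,dm\le C\eps^2\gamma .
\end{equation}
Since $e\le(1+e)\min\{e,1\}$ and $m(K)\le C/\eps$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:fe}
\int_K|f|\sqrt e\,dm\le C\sqrt\eps .
\end{equation}
In particular $W'(u)Du=(2D\cdot Du-f)Du$ is locally integrable, and by truncating $u$ we see that $W(u)\in W^{1,1}_{\rm loc}$. Hence $\xi$ and the stress tensor $T:=e\,\mathrm{Id}-2Du\otimes Du$ belong to $W^{1,1}_{\rm loc}$, and
\begin{equation}\label{eq:T}
D\cdot T=-f\,Du,\qquad \tr T=(n-1)e-\xi,\qquad -e\,\mathrm{Id}\le T\le e\,\mathrm{Id}.
\end{equation}

We call wells the zeros of $W$, and we denote by $d(t)$ the distance of $t\in\R$ from the set of wells. We put $g:=\sqrt W$. We let $I:=(a,b)$ in the double-well case and $I:=\R$ in the periodic case, so that $W$ and $W'$ are bounded on $I$. In both cases $d\le Cg$ on $\R$. We fix $\delta_0\in(0,(b-a)/4)$ such that, for every well $c$ and $|t-c|\le\delta_0$, both $W(t)$ and $(t-c)W'(t)$ lie between $(t-c)^2/C$ and $C(t-c)^2$.

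Estimates of the following kind are used in \cite{HT,RS,BFP}.

\begin{lemma}\label{lem:wells}
If $\psi\colon\R\to\R$ is Lipschitz with $|\psi|\le Mg$, and $\phi\in\Lip_c(\Omega)$, then
\begin{equation}\label{eq:test}
\Big|\int\phi\,\big[2\psi'(u)p^2+\psi(u)W'(u)\big]dm\Big|\le CM\sqrt\eps .
\end{equation}
Moreover, for every $s>0$,
\begin{equation}\label{eq:wells}
\int_{K\cap\{d(u)\le s\}}e\,dm\le C(s+\sqrt\eps),\qquad \int_{K\cap\{u\notin I\}}e\,dm\le C\sqrt\eps .
\end{equation}
\end{lemma}

\begin{proof}
The integral in \eqref{eq:test} equals $-\int\psi(u)(\phi f+2Du\cdot D\phi)\,dm$, so \eqref{eq:test} follows from \eqref{eq:fe} and $|D\phi|\le C\eps$.

Now take $\phi\ge\one_K$. In the first bound of \eqref{eq:wells} we may assume $s\le\delta_0/2$. Let $\psi(t)=t-c$ within distance $s$ of each well $c$, let $\psi=0$ on $\{d\ge\delta_0\}$, and let $\psi$ be affine in between. The bracket in \eqref{eq:test} is at least $e/C$ on $\{d(u)\le s\}$ and at least $-Csp^2$ elsewhere, which gives the bound. The second bound concerns only the double-well case. There we take $\psi(t)=(t-b)^+-(a-t)^+$, for which $\psi W'\ge W$ outside $I$ by convexity.
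\end{proof}

\subsection{Varifolds and a constancy lemma}

Let $V$ be an $(n-1)$-varifold in $\Omega$, with weight $\mu$, whose first variation is $\delta V(Y)=-\int\mathbf H\cdot Y\,d\mu$ for some $\mathbf H\in L^2(\mu)$. We use two known theorems.
\begin{description}
\item[Rectifiability] (Allard \cite[5.5]{All72}). If $\limsup_{r\to0}r^{1-n}\mu(B_r(x))>0$ for $\mu$-a.e.\ $x$, then $V$ is rectifiable.
\item[Locality] (Menne \cite[Theorem 1]{Men}; see also Sch\"atzle \cite{Sch}). If $V$ is integral, then $\mu$-almost all of $\Omega$ is covered by countably many $C^2$ hypersurfaces, on each of which $\mathbf H$ coincides $\mu$-a.e.\ with the classical mean curvature vector.
\end{description}
We also need a weak form of Allard's strong constancy lemma \cite{All86}, whose short proof we recall. Here $B'$ is the unit ball of $\R^{n-1}$.

\begin{lemma}\label{lem:const}
Let $\Theta_j$ be bounded in $L^1(B')$ and converge to a constant $\Theta$ in the sense of distributions. Assume that $\nabla\Theta_j=\dv X_j+Y_j$, where the matrix fields $X_j$ tend to $0$ in $L^1(B')$ and the vector fields $Y_j$ are bounded in $L^1(B')$. Then $\Theta_j\to\Theta$ in measure.
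\end{lemma}

\begin{proof}
After subtracting $\Theta$, multiplying by a cut-off and mollifying at a sufficiently small scale, we may assume that $\Theta=0$ and that all the functions are in $C^\infty_c(B')$. If $\mathcal N$ is the fundamental solution of the Laplacian, then
\[
\Theta_j=\mathcal N*\dv\dv X_j+\mathcal N*\dv Y_j .
\]
The first term tends to $0$ in distributions, and also in measure by the Calder\'on-Zygmund weak $L^1$ estimate. Hence the second term tends to $0$ in distributions. It is relatively compact in $L^1_{\rm loc}$, because $\nabla\mathcal N\in L^1_{\rm loc}$, and so it tends to $0$ in $L^1_{\rm loc}$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:mod}}\label{sec:gamma}

We start with the recovery sequences. Let $J:=\big(-\frac1{2\kappa_a},\frac1{2\kappa_b}\big)$.

\begin{proposition}\label{prop:up}
Let $W$ satisfy (W1)--(W3), let $E$ be a smooth open set with compact boundary $\Sigma$, and let $\rho\in C_c^\infty(J)$ be nonnegative with $\int\rho=1$. There are $u_\eps\in C^2(\R^n;[a,b])$, equal to $\chi_E^{a,b}$ at distance larger than $\eps(L^2+1)$ from $\Sigma$, such that
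\[
\mu_\eps\wto\Hn\mres\Sigma,\qquad L\,\eps^{-2}f^2e\,m\wto 2\sigma^2\Big(\int\rho^2\Big)H^2\,\Hn\mres\Sigma .
\]
\end{proposition}

\begin{proof}
Let $q$ solve $\dot q=\sqrt{W(q)}$ with $q(0)=(a+b)/2$, so that $\int\dot q^2=\sigma/2$. The function $\varkappa:=\ddot q/\dot q=(\sqrt W)'(q)$ tends to $\kappa_a$ at $-\infty$ and to $-\kappa_b$ at $+\infty$. It is bounded, and it is Lipschitz because $\dot\varkappa=W''(q)/2-\varkappa^2$. Define
\[
\eta(s):=\int_{-\infty}^s\Big[\dot q(t)^2-\frac\sigma{2L}\rho\Big(\frac tL\Big)\Big]dt,\qquad w(s):=\int_0^s\frac{\eta}{\dot q^2}\,dt .
\]
Then
\begin{equation}\label{eq:w}
\dot q^2|\dot w|=|\eta|\le\frac\sigma2,\qquad \dot q^2\,(\ddot w+2\varkappa\dot w-1)=-\frac{\sigma}{2L}\rho\Big(\frac sL\Big).
\end{equation}
Choose $\delta\in(0,1/2)$ with $\supp\rho\subset(1-2\delta)J$. Since $\varkappa$ is the derivative of $\log\dot q$, for small $\eps$ we have $\dot q^2\ge\eps^{1-\delta}$ on $(1-2\delta)LJ$. Outside this interval $|\eta|$ is a tail of the integral of $\dot q^2$, so $|\eta|\le C\dot q^2$. Together with \eqref{eq:w}, this yields
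\begin{equation}\label{eq:w2}
|\dot w|+|\ddot w|\le C\eps^{\delta-1}\quad\text{on }\R .
\end{equation}

Let $d_\Sigma$ be the signed distance from $\Sigma$, positive in $E$, and extend $H$ near $\Sigma$ as a constant along the normals. Then $\nabla H\cdot\nabla d_\Sigma=0$ and $\Delta d_\Sigma=-H+O(|d_\Sigma|)$. With $s:=d_\Sigma/\eps$, on $\{|s|\le L^2+1\}$ we put
\[
z:=s+\eps H\,w(s).
\]
By \eqref{eq:w2} we have $|z-s|\le C\eps^\delta L^2$, and $Dz$, $D^2z$ are bounded. Writing $\mathcal R:=\eps^{1+\delta}L^2(1+|\dot w(s)|)$, we compute
\begin{align*}
|Dz|^2&=(1+\eps H\dot w)^2+\eps^4w^2|\nabla H|^2=1+2\eps H\dot w+O(\mathcal R),\\
D\cdot Dz&=\eps H\ddot w+\eps(1+\eps H\dot w)\Delta d_\Sigma+\eps^3w\,\Delta H=\eps H(\ddot w-1)+O(\mathcal R).
\end{align*}

We set $u_\eps:=q(z)$ on $\{|s|\le L^2\}$. On $\{L^2\le|s|\le L^2+1\}$ we interpolate between $q(z)$ and $\chi^{a,b}_E$ by a fixed smooth cut-off function of $|s|-L^2$. There $e$ and $f$ are $O(\exp(-L^2/C))$, which is smaller than any power of $\eps$, so this region is negligible.

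On $\{|s|\le L^2\}$ we have $\dot q(z)=(1+o(1))\dot q(s)$ uniformly, and $|\varkappa(z)-\varkappa(s)|\le C\eps^\delta L^2$. Therefore
\begin{align*}
e&=\dot q(z)^2(1+|Dz|^2)=(2+o(1))\,\dot q(s)^2,\\
f&=2\dot q(z)\big[D\cdot Dz+\varkappa(z)(|Dz|^2-1)\big]=(2+o(1))\,\dot q(s)\big[\eps H(\ddot w+2\varkappa\dot w-1)+O(\mathcal R)\big].
\end{align*}
By \eqref{eq:w},
\[
\eps^{-1}f\sqrt e=-(1+o(1))\frac{\sqrt2\,\sigma H}{L}\rho\Big(\frac sL\Big)+O(\eps^\delta L^2).
\]
In normal coordinates $dm=(1+o(1))\,ds\,d\Hn$, and both limits follow by integrating in $s$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:mod}]
\textsc{Upper bounds.} The infimum of $2\sigma^2\int\rho^2$ over the admissible $\rho$ is $2\sigma^2/|J|=k_W$. Thus, if $E$ is smooth and $\ell<+\infty$, the $\Gamma$-$\limsup$ in Theorem~\ref{thm:main} is at most
\[
\int_{\Sigma\cap\overline\Omega}(\lambda\sigma+\ell k_WH^2)\,d\Hn .
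\]
This expression is upper semicontinuous under $C^2$ convergence of $\Sigma$, and the $\Gamma$-$\limsup$ is lower semicontinuous in $L^1$. So the bound extends to $C^2$ sets, and by hypothesis $\overline\Omega$ can be replaced by $\Omega$.

For Theorem~\ref{thm:mod} we take $w=0$ in the construction, as in \cite{BP}. Then $f=2\eps\dot q(s)\Delta d_\Sigma$ on $\{|s|\le L^2\}$, so $\eps^{-2}f^2m\wto2\sigma H^2\Hn\mres\Sigma$, and we conclude in the same way.

\smallskip
\textsc{Lower bounds.} Let $u_\eps\to\chi^{a,b}_E$ in $L^1_{\rm loc}(\Omega)$. We may pass to a sequence along which the functionals tend to their lower limit, assumed finite, and $\mu_\eps\wto\mu$. The Modica-Mortola inequality gives $\mu\ge\Hn\mres(\Sigma\cap\Omega)$, which settles the case $\ell=0$.

In the other cases Theorem~\ref{thm:int} shows that $\mu$ is the weight of an integral varifold. Two $C^2$ hypersurfaces have the same mean curvature vector $\Hn$-a.e.\ on their intersection, so the locality theorem gives $|\mathbf H|=|H|$ at $\Hn$-a.e.\ point of $\Sigma\cap\Omega$. Hence $\int|\mathbf H|^2d\mu\ge\mathcal W(\Sigma,\Omega)$, and \eqref{eq:lsc} gives the claims. When $\ell=+\infty$ it forces $\mathcal W(\Sigma,\Omega)=0$.
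\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:below}]
Proposition~\ref{prop:up} gives (i) for smooth sets with compact boundary, and (ii) for the area measures of their boundaries. It remains to approximate and take a diagonal family. For (i), these sets are dense in $L^1$ and in perimeter. For (ii), finite sums of Dirac masses are dense. Moreover $t\delta_x$ is the limit of the area measures of $j$ disjoint spheres of area $t/j$, which fit in a ball around $x$ of radius $Cj^{1/n-1/(n-1)}\to0$.
\end{proof}

\section{The discrepancy and the tails of the transition layer}\label{sec:est}

\subsection{The positive part of the discrepancy}

On $\{p>0\}$ let $\nu:=Du/p$ and $\Pi:=\mathrm{Id}-\nu\otimes\nu$, and define
\[
\mathrm{II}:=\frac{\Pi\,D^2u\,\Pi}p,\qquad h:=\tr\mathrm{II}=D\cdot\nu,\qquad N:=h\nu-(\nu\cdot D)\nu=\frac{(\tr D^2u)\nu-D^2u\,\nu}{p}.
\]
We also set $Q:=p|N|$. Note that $|h|=|N\cdot\nu|\le|N|$. From $D\xi=2D^2u\,Du-W'(u)Du$ we get
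\begin{equation}\label{eq:Dxi}
D\xi=f\,Du-2p^2N,\qquad\text{hence}\qquad |D\xi|\le p\,(|f|+2Q).
\end{equation}
For smooth $u$ the third derivatives cancel in the divergence of $N$:
\begin{equation}\label{eq:divN}
D\cdot N=h^2-\sum_{i,j}D_i\nu_j\,D_j\nu_i=h^2-|\mathrm{II}|^2 .
\end{equation}
This is the classical divergence form of the scalar curvature of the level sets; a related identity is used for phase fields in \cite{BM10}. We test it with a function of the discrepancy.

\begin{lemma}\label{lem:key}
Let $0<\tau\le1$ and $A_\tau:=\{\xi>\tau^2\}$. For every nonnegative $\phi\in C^1_c(\Omega)$,
\begin{equation}\label{eq:key}
\|\phi Q\|_{A_\tau}\le\|\phi f\|_{A_\tau}+2\|p\,D\phi\|_{A_\tau}.
\end{equation}
Consequently, with $C$ independent of $\tau$,
\begin{equation}\label{eq:key2}
\|f\|_{\{e\ge\tau^2\}}+\|Q\|_{K\cap A_\tau}\le C\eps\Big(1+\frac{\sqrt\gamma}\tau\Big).
\end{equation}
\end{lemma}

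\begin{proof}
The bound on $f$ in \eqref{eq:key2} follows from \eqref{eq:hyp}. Since $A_\tau\subset\{e\ge\tau^2\}$, the bound on $Q$ then follows from \eqref{eq:key}.

Let $\Phi\in C^1(\R)$ be bounded, with $0\le\Phi'\le1$ and $\Phi=0$ on $(-\infty,\tau^2]$. We claim that
\begin{equation}\label{eq:ident}
\int_{A_\tau}\Big\{\phi^2\big[\Phi'(\xi)(fph-2Q^2)+\Phi(\xi)(h^2-|\mathrm{II}|^2)\big]+2\phi\,\Phi(\xi)\,N\cdot D\phi\Big\}dm=0 .
\end{equation}
Take $\omega\in C^1_c(\R)$ with $\omega(0)=1$, and $M>0$. For a smooth function $u$, integrate the divergence of $\phi^2\omega(u/M)\Phi(\xi)N$. By \eqref{eq:Dxi} and \eqref{eq:divN} we obtain \eqref{eq:ident} with the integrand multiplied by $\omega(u/M)$, and with the additional term $M^{-1}\phi^2\omega'(u/M)\Phi(\xi)ph$. All terms are supported where $p\ge\tau$ and $u$ is bounded. They are polynomials of degree at most two in $D^2u$, with coefficients that are bounded continuous functions of $(x,u,Du)$. By approximation the identity therefore holds for $u\in W^{2,2}_{\rm loc}$. Since $f\in L^2(A_\tau)$, we can let $M\to+\infty$ and obtain \eqref{eq:ident}.

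By dominated convergence, \eqref{eq:ident} also holds with $\Phi(\xi)=(\xi-\tau^2)^+$ and $\Phi'(\xi)=\one_{A_\tau}$. As $W\ge0$, we have $\Phi(\xi)\le p^2$, whence $\Phi(\xi)h^2\le Q^2$ and $\Phi(\xi)|N|\le pQ$. Thus
\[
\int_{A_\tau}\phi^2Q^2\,dm\le\int_{A_\tau}\phi Q\,\big(\phi|f|+2p|D\phi|\big)dm .
\]
The left-hand side is finite, so \eqref{eq:key} follows.
\end{proof}

\begin{corollary}\label{cor:pos}
We have $\int_K\xi^+dm\le C\eps^{1/(4n)}$.
\end{corollary}

\begin{proof}
Let $v:=(\xi-\tau^2)^+$, with $0<\tau\le1$. On every compact set, \eqref{eq:Dxi} and \eqref{eq:key2} give $\int|\nabla v|\,dx=\int|Dv|\,dm\le C\eps/\tau$. Also $\int v\,dx\le C\eps$ and $\Leb^n(A_\tau)\le C\eps/\tau^2$. By the H\"older and Sobolev inequalities,
\[
\int_Kv\,dm\le\frac1\eps\,\Leb^n(A_\tau)^{1/n}\Big(\int_Kv^{\frac n{n-1}}dx\Big)^{\frac{n-1}n}\le C\eps^{1/n}\tau^{-2}.
\]
Next, $\xi^+\le v+\min\{e,\tau^2\}$. By \eqref{eq:wells} and $m(\{d(u)>s\})\le C/s^2$,
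\[
\int_K\min\{e,\tau^2\}\,dm\le C\big(s+\sqrt\eps+\tau^2s^{-2}\big).
\]
We choose $s=\eps^{1/(4n)}$ and $\tau^2=s^3$.
\end{proof}

\subsection{The volume of the layer}

The functional $G_\eps$ says little about $f$ where $e$ is very small. We now cut that region away and measure what is left. In this subsection we fix
\[
\tau^2:=\eps\sqrt\gamma,\qquad g_\tau:=\sqrt{W+\tau^2},\qquad P:=\max\{p,g_\tau(u)\},\qquad \theta:=\min\{(P/\tau-2)^+,1\}.
\]
We write $A:=A_\tau=\{p>g_\tau(u)\}$ and $R:=(|f|+2Q\one_A)\one_{\{\theta>0\}}$. We have $\eps\le\tau\le\sqrt\eps$ and $\tau^2\le P^2\le e+\tau^2$. In particular $e\ge\tau^2$ where $\theta>0$, and \eqref{eq:key2} gives
\begin{equation}\label{eq:R}
\|R\|_K\le C\tau .
\end{equation}
Since $P^2=W(u)+\tau^2+(\xi-\tau^2)^+$, it follows from \eqref{eq:Dxi} that
\begin{equation}\label{eq:Dtheta}
D\theta=\frac{\one_{\{2\tau<P<3\tau\}}}{2\tau}\Big(W'(u)\frac{Du}P+R_1\Big),\qquad |R_1|\le R .
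\end{equation}

Let $\zeta:=\min\{(2-2d/\delta_0)^+,1\}$, which is a cut-off around the wells. Define $\eta_0(t):=|\zeta'(t)|/\kappa_c$ if $t$ is within distance $\delta_0$ of the well $c$, and $\eta_0(t):=0$ otherwise. Then
\begin{equation}\label{eq:eta0}
\eta_0(u)\,p\le Ce,\qquad \bar\eta:=\int_a^b\eta_0=\frac1{\kappa_a}+\frac1{\kappa_b}.
\end{equation}

\begin{lemma}\label{lem:volume}
For every nonnegative $\phi\in\Lip_c(\Omega)$,
\begin{gather}
\mathcal V:=\int\phi^2\theta^2\,\frac\tau P\,dm\le C,\label{eq:vol1}\\
\int\phi^2\theta^2\,\frac{p^2}e\,dm\le C+(1+o(1))\frac L4\int\phi^2\eta_0(u)\,p\,dm .\label{eq:vol2}
\end{gather}
\end{lemma}

\begin{proof}
Let $Z:=Du/P$, so that $|Z|\le1$. Almost everywhere in $A$ we have $|Z|=1$ and $D\cdot Z=h$. Almost everywhere outside $A$ we have $D\cdot Z=g_\tau'(u)(1-|Z|^2)+f/(2P)$. Hence, on $\{\theta>0\}$,
\begin{equation}\label{eq:divZ}
\big|D\cdot Z-g_\tau'(u)(1-|Z|^2)\big|\le R/P .
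\end{equation}

Let $\psi$ be a bounded Lipschitz function on $\{d\le\delta_0\}$ with $\psi W'\ge0$ and $\psi^2\le Cg_\tau/\tau$, and put
\[
J_\psi:=\psi'(u)\frac{p^2}P+\psi(u)g_\tau'(u)(1-|Z|^2).
\]
The field $\theta^2(\zeta\psi)(u)Z$ is a Lipschitz function of $(u,Du)$, so it belongs to $W^{1,2}_{\rm loc}$. We multiply it by $\phi^2$ and integrate the divergence. In the term containing $D\theta$, the first summand of \eqref{eq:Dtheta} has a favourable sign, because $\psi W'\ge0$. Using \eqref{eq:divZ} we get
\[
\int\phi^2\theta^2\zeta(u)J_\psi\,dm\le\int\phi^2|\zeta'\psi|(u)\,p\,dm+\int\phi\,\theta\,\frac{|\zeta\psi|(u)}P\big(4\phi R+2P|D\phi|\big)dm .
\]
We have $\|P\,D\phi\|_\Omega^2\le C\eps^2(1+\tau^2/\eps)\le C\tau^2$. By \eqref{eq:R} and $\psi(u)^2\le CP/\tau$ we conclude that
\begin{equation}\label{eq:J}
\int\phi^2\theta^2\zeta(u)J_\psi\,dm\le\int\phi^2|\zeta'\psi|(u)\,p\,dm+C\sqrt{\mathcal V}.
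\end{equation}

We apply \eqref{eq:J} twice, using two elementary facts. First, the integral of $1+p$ over $\{d(u)\ge\delta_0/2\}$ with respect to $m$ is bounded by the energy. Second, if $c$ is a well and $y:=t-c\in[-\delta_0,\delta_0]$, then $g_\tau(t)$ is comparable to $\sqrt{y^2+\tau^2}$ and $g_\tau'(t)$ is comparable to $y/\sqrt{y^2+\tau^2}$.

\smallskip
\textsc{Proof of \eqref{eq:vol1}}: Take $\psi(t)=\arctan(y/\tau)$, so that $\psi'\ge\tau/(Cg_\tau^2)$. On $A$ this gives $J_\psi=\psi'(u)p\ge\tau/(CP)$. On $\{\theta>0\}\setminus A$ we have $P=g_\tau(u)>2\tau$, hence $|y|\ge\tau/C$ and $\psi g'_\tau\ge1/C$. There
\[
J_\psi\ge\frac{\tau}{CP}|Z|^2+\frac1C(1-|Z|^2)\ge\frac\tau{CP}.
\]
So \eqref{eq:J} yields $\mathcal V\le C+C\sqrt{\mathcal V}$, and $\mathcal V$ is finite.

\smallskip
\textsc{Proof of \eqref{eq:vol2}}: Take $\psi(t)=\int_c^t g_\tau^{-1}$. It is comparable to $\operatorname{arsinh}(y/\tau)$, so it is admissible. Moreover $\psi g_\tau'$ is nonnegative, and is at least $1$ where $g_\tau\ge C\tau$. On $A$ we have $J_\psi=p/g_\tau(u)$, while outside $A$
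\[
J_\psi=|Z|^2+(\psi g_\tau')(u)(1-|Z|^2)\ge1-\frac{C\tau}P\ge\frac p{g_\tau(u)}-\frac{C\tau}P .
\]
In both cases
\[
\frac{2p^2}e\le\frac{2p^2}{p^2+g_\tau(u)^2}+\frac{2\tau^2}{e+\tau^2}\le\frac p{g_\tau(u)}+\frac{2\tau}P\le J_\psi+\frac{C\tau}P .
\]
Finally $W(t)=(\kappa_c^2+o(1))y^2$ as $y\to0$, and $|\log\tau|=L/2+O(\log L)$. Hence $|\psi|\le(1+o(1))L/(2\kappa_c)$ on $[c-\delta_0,c+\delta_0]$ as $\eps\to0$. Now \eqref{eq:vol2} follows from \eqref{eq:J} and \eqref{eq:vol1}.
\end{proof}

We can now truncate the stress tensor. We set $\alpha:=\theta^3$ in cases (a) and (b), $\alpha:=1$ in case (c), and $S:=\alpha T$.

\begin{lemma}\label{lem:S}
We have $S\in W^{1,1}_{\rm loc}$. Moreover $\alpha=1$ on $\{d(u)\ge C\sqrt\eps\}$, and $\int_K(1-\alpha)e\,dm\le C\sqrt\eps$. In case {\rm(a)}, $\int_K|\dv S|\,dm\le C\sqrt L$. In cases {\rm(b)} and {\rm(c)},
\begin{equation}\label{eq:divS}
\int_K|\dv S|\,dm\le C,\qquad \int_K\big|\dv S+\eps^{-1}\alpha f\,Du\big|\,dm\to0 .
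\end{equation}
\end{lemma}

\begin{proof}
Case (c) follows from \eqref{eq:T} and the Cauchy-Schwarz inequality, so let $\alpha=\theta^3$. Where $\theta<1$ we have $d(u)\le C\tau$, and we can apply \eqref{eq:wells}. On $\{2\tau<P<3\tau\}$ we have $|T|\le C\tau^2$ and $|W'(u)|\le C\tau$. Hence $S\in W^{1,1}_{\rm loc}$, and by \eqref{eq:T}, \eqref{eq:Dtheta}, \eqref{eq:R} and \eqref{eq:vol1},
\[
\int_K\big|\dv S+\eps^{-1}\alpha f\,Du\big|\,dm\le\frac{C\tau}\eps\int_{K\cap\{P<3\tau\}}\theta^2(\tau+R)\,dm\le\frac{C\tau^2}\eps=C\sqrt\gamma .
\]
Furthermore, by \eqref{eq:hyp}, \eqref{eq:vol2} and \eqref{eq:eta0},
\[
\frac1\eps\int_K\alpha|f|\,p\,dm\le C\sqrt\gamma\,\Big(\int_K\theta^2\Big(p^2+\frac{p^2}e\Big)dm\Big)^{1/2}\le C\sqrt{\gamma L}.
\]
It remains to recall that $\gamma=1$ in case (a) and $\gamma=1/L$ in case (b).
\end{proof}

\section{An integrality result in every dimension}\label{sec:int}

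\begin{proof}[Proof of Theorem~\ref{thm:int}]
The proof has seven steps. The first two cover all three cases, and the others concern (b) and (c). We use the measures
\[
\tilde\mu_\eps:=\sigma^{-1}\alpha e\,m,\qquad\tilde\xi^\pm_\eps:=\sigma^{-1}\alpha\xi^\pm m,\qquad\beta_\eps:=\sigma^{-1}|\dv S|\,m .
\]
By Lemma~\ref{lem:S}, $(\mu_\eps-\tilde\mu_\eps)(K)\to0$.

\step{1} \emph{Monotonicity at most points.}
Fix $K$, and $r_0\in(0,1)$ such that the closed $r_0$-neighborhood $K'$ of $K$ lies in $\Omega$. For $x\in K$ write $B_r=B_r(x)$ and $M(r):=\tilde\mu_\eps(B_r)$, which is absolutely continuous in $r$. Integrating the divergence of $y\mapsto S(y)(y-x)$ over $B_r$ and using \eqref{eq:T}, we find for a.e.\ $r<r_0$
\begin{equation}\label{eq:mon}
rM'(r)\ge(n-1)M(r)+\tilde\xi_\eps^-(B_r)-\tilde\xi_\eps^+(B_r)-r\beta_\eps(B_r).
\end{equation}
Given $\delta,H_0>0$, let $F_\eps=F_\eps(\delta,H_0)$ be the set of $x\in K$ such that $M(\eps)\ge\delta\eps^{n-1}$ and
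\begin{equation}\label{eq:good}
\tilde\xi^+_\eps(B_r)\le M(r)/L,\qquad\beta_\eps(B_r)\le H_0M(r)\qquad\forall r\in[\eps,r_0].
\end{equation}
For $x\in F_\eps$ and $r_1\in[\eps,r_0]$, we divide \eqref{eq:mon} by $rM(r)$ and integrate. This gives
\begin{equation}\label{eq:mon2}
\log\frac{M(r_1)}{r_1^{n-1}}\ge\log\delta-1-H_0r_1+\int_\eps^{r_1}\frac{\tilde\xi^-_\eps(B_r)}{M(r)}\,\frac{dr}r .
\end{equation}
We claim that
\begin{equation}\label{eq:bad}
\tilde\mu_\eps(K\setminus F_\eps)\le\omega(\delta)+C\,\frac{\beta_\eps(K')}{H_0}+o(1),
\end{equation}
where $\omega(\delta)\to0$ as $\delta\to0$, and $o(1)\to0$ as $\eps\to0$ for fixed $\delta$, uniformly in $H_0$.

By the Besicovitch covering theorem, the set where \eqref{eq:good} fails has $\tilde\mu_\eps$-measure at most $CL\,\tilde\xi^+_\eps(K')+C\beta_\eps(K')/H_0$. The first term tends to zero by Corollary~\ref{cor:pos}.

Now let $\mathcal E$ be the set of $x\in K$ with $M(\eps)<\delta\eps^{n-1}$. Fix $s>0$ and let $v:=\min\{(2d(u)/s-1)^+,1\}$. For small $\eps$ we have $v+|Dv|\le C_s\alpha e$. At a point of $\mathcal E$, the Sobolev inequality for $v$ in $B_\eps$ gives
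\[
\eps^{1-n}m\big(B_\eps\cap\{d(u)>s\}\big)\le C_s\big(\eps^{1-n}M(\eps)\big)^{\frac n{n-1}}\le C_s\,\delta^{\frac1{n-1}}\,\eps^{1-n}M(\eps).
\]
Covering $\mathcal E$ by such balls with bounded overlap, we get $m(\mathcal E\cap\{d(u)>s\})\le C_s\delta^{1/(n-1)}$. On $\{u\in I\}$ we have $e\le C+\xi^+$. So \eqref{eq:wells} and Corollary~\ref{cor:pos} yield
\[
\limsup_{\eps\to0^+}\tilde\mu_\eps(\mathcal E)\le Cs+C_s\delta^{1/(n-1)} .
\]
We take as $\omega(\delta)$ the infimum of the right-hand side over $s$, and \eqref{eq:bad} is proved.

\step{2} \emph{Equipartition.}
Take $H_0=L$ and $r_1=1/L$. For small $\eps$ and $x\in F_\eps$, the integral in \eqref{eq:mon2} is at most $n\log L$, whereas $\int_\eps^{r_1}dr/r=L-\log L$. Hence some ball centered at $x$ satisfies
\[
\tilde\xi^-_\eps(B_r)\le\frac{2n\log L}L\,\tilde\mu_\eps(B_r).
\]
The Besicovitch theorem gives $\tilde\xi^-_\eps(F_\eps)\to0$. On the other hand $\tilde\xi^-_\eps\le\tilde\mu_\eps$ and $\beta_\eps(K')\le C\sqrt L$, so \eqref{eq:bad} gives $\limsup\tilde\xi_\eps^-(K\setminus F_\eps)\le\omega(\delta)$. As $\delta$ is arbitrary, $\tilde\xi^-_\eps(K)\to0$. With Corollary~\ref{cor:pos} and Lemma~\ref{lem:S} we obtain $|\xi_\eps|(K)\to0$.

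\smallskip
From now on we are in case (b) or (c), and $\mu_\eps\wto\mu$. We pass to a subsequence realizing the relevant lower limit in \eqref{eq:lsc}.

\step{3} \emph{All levels carry the same area.}
We show that for every $\phi\in\Lip_c(\Omega)$
\begin{equation}\label{eq:levels}
\int\phi\,\eta_0(u)\,p\,dm\to\bar\eta\int\phi\,d\mu .
\end{equation}
Let $\Psi(t):=\int_a^t(\eta_0-2\bar\eta g/\sigma)$ for $t\in I$, and $\Psi:=0$ outside $I$. This function vanishes at all the wells, and satisfies $|\Psi'|\le Cg$ and $|\Psi|\le Cg^2$. Thus $\psi:=\Psi/g$ is Lipschitz and $|\psi|\le Cg$. We have
\[
2\psi'(u)p^2+\psi(u)W'(u)=2\psi'(u)\xi+2\Psi'(u)g(u)=2\Psi'(u)p+O(|\xi|),
\]
because $g(u)|g(u)-p|\le|\xi|$. By \eqref{eq:test} and Step 2, $\int\phi\,\Psi'(u)p\,dm\to0$. Since $|e-2g(u)p|\le|\xi|$, and the set $\{u\notin I\}$ is negligible by \eqref{eq:wells} and \eqref{eq:eta0}, this is \eqref{eq:levels}.

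\step{4} \emph{Mean curvature and rectifiability.}
Define varifolds by
\[
V_\eps(\varphi):=\frac2\sigma\int_{\{p>0\}}\varphi(x,\nu^\perp)\,p^2\,dm .
\]
Up to a subsequence $V_\eps\wto V$, and the weight of $V$ is $\mu$ by Step 2. Since $T=2p^2\Pi-\xi\,\mathrm{Id}$, Step 2 and Lemma~\ref{lem:S} give, for $Y\in C^1_c(\Omega;\R^n)$,
\[
\sigma\,\delta V(Y)=\lim_{\eps\to0^+}\int S:\nabla Y\,dm=\lim_{\eps\to0^+}\frac1\eps\int\alpha f\,Du\cdot Y\,dm .
\]
In case (b) we use the Cauchy-Schwarz inequality, \eqref{eq:vol2} with $\phi=|Y|$, and \eqref{eq:levels}:
\[
\sigma^2|\delta V(Y)|^2\le\liminf_{\eps\to0^+}G_\eps\int|Y|^2\theta^2\frac{p^2}e\,dm\le\Big(\lim_{\eps\to0^+}L\,G_\eps\Big)\frac{\bar\eta}4\int|Y|^2d\mu .
\]
In case (c), similarly,
\[
\sigma^2|\delta V(Y)|^2\le\lim_{\eps\to0^+}\widehat G_\eps\int|Y|^2p^2\,dm=\Big(\lim_{\eps\to0^+}\widehat G_\eps\Big)\frac\sigma2\int|Y|^2d\mu .
\]
Since $k_W=4\sigma^2/\bar\eta$, the varifold $V$ has a mean curvature $\mathbf H\in L^2(\mu)$ satisfying \eqref{eq:lsc}.

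Now keep $\delta$ and $H_0$ fixed, and let $F_0$ be the closed set of all cluster points of sequences $x_\eps\in F_\eps(\delta,H_0)$. By \eqref{eq:mon2}, $\mu$ has positive lower $(n-1)$-density at each point of $F_0$. A compact set disjoint from $F_0$ is eventually disjoint from $F_\eps$. Hence \eqref{eq:bad} and \eqref{eq:divS} give
\[
\mu(\operatorname{int}K\setminus F_0)\le\omega(\delta)+C/H_0 .
\]
As $\delta$, $H_0$ and $K$ are arbitrary, the density is positive $\mu$-a.e., and $V$ is rectifiable by Allard's theorem. It remains to show that its multiplicity is an integer.

\step{5} \emph{A bound on second derivatives.}
We claim that $\int_K\mathcal B\,dm\le C$, where
\[
\mathcal B:=|\dv S|+\frac e{(d(u)+\sqrt\eps)^{1/2}}+W(u)\,|D^2u|^2\,\one_{\{u\in I,\ \xi\le1\}} .
\]
For the first term this is \eqref{eq:divS}. For the second it follows by summing \eqref{eq:wells} over dyadic values of $s$.

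For the third, take $\phi\in C^1_c(\Omega)$ equal to $1$ on $K$, and $\omega_1\in C^1(\R;[0,1])$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$. Let $v:=\phi^2\,(W\one_I)(u)\,\omega_1(\xi)^2$. This is a bounded $C^1$ function of $(x,u,Du)$ with bounded gradient, and $p\le C$ on its support. Therefore the identity
\[
\int v\,\big[|D^2u|^2-(\tr D^2u)^2\big]dm=-\int Dv\cdot\big[D^2u\,Du-(\tr D^2u)Du\big]dm
\]
extends from smooth functions to $W^{2,2}_{\rm loc}$. By \eqref{eq:Dxi}, and since $|W'|\le Cg$ on $I$, we have $|Dv|\le C\sqrt v\,\big(1+(|f|+Q)\one_{A_1}\big)$. Young's inequality gives
\[
\int v|D^2u|^2dm\le C\int v\,\big(W'(u)^2+f^2\big)dm+C\int_{\supp\phi}\big[p^2+(f^2+Q^2)\one_{A_1}\big]dm .
\]
Since $v\le C\min\{e,1\}$, the right-hand side is bounded by \eqref{eq:hyp} and by \eqref{eq:key2} with $\tau=1$.

\step{6} \emph{Choice of a line.}
We reduce integrality to a count along a single line by means of the constancy lemma. This device goes back to \cite{All86}; see also \cite{DRP} in the Allen-Cahn setting.

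Up to a subsequence, $\mathcal B\,m$ converges to a Radon measure $\beta$. At $\mu$-a.e.\ point $x_0$ the varifold $V$ has a tangent plane, with multiplicity $\vartheta\in(0,+\infty)$, and $\limsup_{r\to0}r^{1-n}\beta(\overline B_r(x_0))<+\infty$. Fix such a point. We may assume that $x_0=0$ and that the plane is $\{x_n=0\}$. Let $D'u$ denote the first $n-1$ components of $Du$.

Given $r_j\to0$ and a subsequence $\eps_j$, we put
\begin{gather*}
[F]_j(y):=\frac1{\eps_j}\int_{-r_j}^{r_j}F(r_jy,t)\,dt\qquad\text{for }y\in B',\\
\mathcal D:=|\xi|+|D'u|^2+\big(1-\alpha+\one_{\{u\notin I\}}+\one_{\{|x_n|\ge r_j/2\}}\big)e,
\end{gather*}
where all quantities refer to $u_{\eps_j}$. The integral of $[F]_j$ over $B'$ is $r_j^{1-n}\int F\,dm$, taken over $r_jB'\times(-r_j,r_j)$. By a diagonal argument we choose $\eps_j=o(r_j)$ so that the dilations of $V_{\eps_j}$ by $1/r_j$ converge to the plane with multiplicity $\vartheta$. Using also Steps 2 and 5, \eqref{eq:wells} and Lemma~\ref{lem:S}, we can arrange that
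\[
\int_{B'}[e+\mathcal B]_j\,dy\le C,\qquad\int_{B'}[\mathcal D]_j\,dy\to0,\qquad [e]_j\to\sigma\vartheta\ \text{ in distributions on }B'.
\]

Let $\zeta_0\in C^1_c((-1,1);[0,1])$ be equal to $1$ on $[-1/2,1/2]$. Put $\zeta_j:=\zeta_0(x_n/r_j)$ and $\Theta_j:=[\zeta_j\alpha e]_j$, so that $\Theta_j-[e]_j\to0$ in $L^1(B')$. For $i<n$,
\[
\sum_{l<n}\partial_{y_l}[\zeta_jS_{il}]_j=r_j\big[\zeta_j(\dv S)_i\big]_j+\big[\zeta_0'(x_n/r_j)S_{in}\big]_j ,
\]
and the right-hand side tends to $0$ in $L^1(B')$. For $i,l<n$, the difference between $[\zeta_jS_{il}]_j$ and $\Theta_j\delta_{il}$ is at most $2[\mathcal D]_j$. By Lemma~\ref{lem:const}, $[e]_j\to\sigma\vartheta$ in measure.

Passing to subsequences and using Fatou's lemma, we find $y\in B'$ such that
\begin{equation}\label{eq:line}
[e]_j(y)\to\sigma\vartheta,\qquad[\mathcal D]_j(y)\to0,\qquad[\mathcal B]_j(y)\le C .
\end{equation}
We can also require that, for every $j$, the restrictions of $u$ and $Du$ to the vertical segment through $(r_jy,0)$ are absolutely continuous, with the expected derivatives.

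\step{7} \emph{Counting the transitions.}
We parametrize this segment by $s=x_n/\eps_j\in(-l_j,l_j)$, where $l_j=r_j/\eps_j\to+\infty$. Let $U(s)$ be the restriction of $u$, so that $U\in C^1$ and $U'=D_nu$. Fix $\delta\in(0,\delta_0)$ and let $I_\delta:=I\cap\{d>\delta\}$. Take a Lipschitz function $\omega_2\colon\R\to[0,1]$ equal to $1$ on $I_\delta$ and to $0$ outside $I_{\delta/2}$, and consider along the segment
\[
F:=\omega_2(U)\min\{1,|\xi|+|D'u|^2\}.
\]
By \eqref{eq:line}, $\int F^2ds\to0$. Since $p\le C$ where $U\in I$ and $|\xi|\le1$, we also have $|F'|^2\le C_\delta(e+\mathcal B)$, so $\int|F'|^2ds\le C_\delta$. Hence $F\to0$ uniformly. For large $j$ it follows that
\[
(U')^2=W(U)+\xi-|D'u|^2>0\qquad\text{wherever }U\in I_\delta .
\]

The energy on $\{|s|\ge l_j/2\}$ tends to zero. So for large $j$ there are $s_-<-l_j/2$ and $s_+>l_j/2$ with $d(U(s_\pm))<\delta$. On each component of $(s_-,s_+)\cap\{U\in I_\delta\}$, the function $U$ is then strictly monotone and runs through a whole component of $I_\delta$. On such a component
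\[
\int2g(U)|U'|\,ds=\sigma_\delta:=2\int_{a+\delta}^{b-\delta}g .
\]
Moreover $\big|e-2g(U)|U'|\big|=|D'u|^2+(|U'|-g(U))^2\le2\mathcal D$. The integral of $e$ over the rest of the segment is at most
\[
[\mathcal D]_j(y)+(\delta+\sqrt{\eps_j})^{1/2}\,[\mathcal B]_j(y).
\]
By \eqref{eq:line}, $\dist(\sigma\vartheta,\sigma_\delta\mathbb Z)\le C\sqrt\delta$, with $C$ independent of $\delta$. Since $\sigma_\delta\to\sigma$ as $\delta\to0$, we conclude that $\vartheta\in\N$.
\end{proof}

\end{document}
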